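\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remarknonum}{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\oo}{\mathfrak o}
\newcommand{\X}{\mathcal X}
\newcommand{\UU}{\mathcal U}
\newcommand{\ty}[1]{\mathsf{#1}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Boundedness of lattices in exceptional Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice, cocompact or not, in a higher rank simple Lie group with finite centre of type $\ty G_2$, $\ty F_4$, $\ty E_7$ or $\ty E_8$. We prove that every conjugation-invariant norm on $\Gamma$ has finite diameter. It follows that all conjugacy classes and all words have finite width in $\Gamma$. The results are unconditional.
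\end{abstract}

\maketitle

\section{Introduction and statements of results}

A group is \emph{bounded}, in the terminology of Burago, Ivanov and Polterovich \cite{BIP}, if it carries no unbounded conjugation-invariant norm. For a group generated by a finite set $X$ this means that, for some $n$, every element is a product of at most $n$ conjugates of elements of $X^{\pm1}$ \cite[Corollary 2.5]{KLM}.

Lattices of rank one are unbounded because they have unbounded quasimorphisms. This obstruction disappears in higher rank \cite{BM}, and finite index subgroups of higher rank arithmetic Chevalley groups are bounded, as a consequence of bounded generation \cite{GKT}. K\k{e}dra, Libman and Martin \cite{KLM} record the boundedness of cocompact lattices as an open problem. Bounded generation is of no help there, since it fails for these lattices \cite{CRRZ}. We solve the problem for four of the five exceptional types.

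\subsection*{Lattices of exceptional type}

\begin{theorem}\label{T:main}
Let $\mathcal G$ be a connected semisimple Lie group with finite centre and no compact factors. Suppose that $\mathcal G$ has a simple factor of real rank at least two and of absolute type $\ty G_2$, $\ty F_4$, $\ty E_7$ or $\ty E_8$. Then every irreducible lattice in $\mathcal G$ is bounded.
\end{theorem}

In particular, the theorem covers all lattices in
\[
G_{2(2)},\quad F_{4(4)},\quad E_{7(7)},\quad E_{7(-5)},\quad E_{7(-25)},\quad E_{8(8)},\quad E_{8(-24)}
\]
and in the four corresponding complex groups.

\begin{remarknonum}
The closest earlier result is due to Avni and Meiri \cite{AM}. Assuming the Generalized Riemann Hypothesis, they prove that conjugacy classes have finite width in many $S$-arithmetic subgroups of anisotropic spin groups in at least $17$ variables. They conjecture a quantitative form of this for all higher rank arithmetic groups. We know of no earlier result, even a conditional one, for a cocompact lattice of exceptional type.
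\end{remarknonum}

\begin{remarknonum}
We do not settle the problem for all higher rank lattices. Among the exceptional groups, type $\ty E_6$ and products of copies of the rank one group $F_{4(-20)}$ are not covered. The method says nothing about unit groups of division algebras, and it gives no explicit bounds.
\end{remarknonum}

\subsection*{Applications to width}

A subset $Y$ of a group has \emph{finite width} if the elements of $\langle Y\rangle$ are products of a bounded number of elements of $Y^{\pm1}$. For the commutator word, the next result answers a question of Burger and Monod \cite{BM} for our lattices.

\begin{corollary}
In a lattice $\Gamma$ as in Theorem \ref{T:main}, every conjugation-invariant subset has finite width. In particular this holds for each conjugacy class, for the set of commutators, and for the set of values of any word.
\end{corollary}

\begin{proof}
By the Normal Subgroup Theorem \cite{Mar}, $\langle Y\rangle$ is finite or is again an irreducible lattice. The word norm defined by $Y$ is conjugation-invariant on it.
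\end{proof}

\subsection*{An application to strong boundedness}

A group is \emph{strongly bounded} \cite{KLM} if the diameter of the conjugation-invariant word norm of a finite normally generating set is bounded in terms of the size of that set. The groups $\SL(n,\mathbb Z)$, $n\ge3$, have this property. Our cocompact lattices separate the two notions.

\begin{corollary}
A cocompact lattice $\Gamma$ as in Theorem \ref{T:main} is bounded but not strongly bounded.
\end{corollary}

\begin{proof}
By arithmeticity, $\operatorname{Ad}\Gamma$ lies in $G^{\rm ad}(K)$, where $G$ is anisotropic over a number field $K$. In each of our four types, the Tits indices of all isotropic forms over local fields share a distinguished vertex. So $G^{\rm ad}(K_w)$ is compact at some real place $w$, by the Hasse principle for parabolic subgroups \cite{Ha}. The image of $\Gamma$ in this group is dense, and \cite[Theorem 1.6]{KLM} applies.
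\end{proof}

\subsection*{The method and its sources}

Like Carter, Keller and Paige \cite{Mo} and Avni and Meiri \cite{AM}, we treat boundedness as a congruence subgroup problem for an ultrapower. The ordinary congruence subgroup problem for the anisotropic groups considered here was solved by Rapinchuk; see \cite{PrR}. For the ultrapower the kernel is not profinite, and every generation statement is needed with a uniform bound.

Section \ref{S:spin} adapts Kneser's argument with quadrics \cite{Kn}. Sections \ref{S:su3} and \ref{S:rational} give bounded versions of simplicity theorems for rational points. They use tori split by a quadratic extension, as in the work of Weisfeiler and Chernousov; see \cite{Ch} and \cite[Chapter 9]{PR}. Section \ref{S:tame} carries centrality from spin subgroups to the exceptional group along galleries of bounded length. It is related to the centrality criteria of Raghunathan and of Prasad and Rapinchuk \cite{PrR}. Section \ref{S:symbols} bounds the resulting central extension by means of commuting pairs of rational elements, as in \cite{AM}. This is the step at which \cite{AM} needs the Riemann Hypothesis. We avoid it by combining a reciprocity law for quaternions with the Cayley--Hamilton trick of Carter and Keller \cite{CK}.

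\section{Ultrapowers and thick subgroups}\label{S:ultra}

\noindent\textbf{Assumptions and notation.}
Let $K$ be a number field with ring of integers $O$. Let $G\subset\operatorname{GL}_n$ be a simply connected $K$-group of type $\ty G_2$, $\ty F_4$, $\ty E_7$ or $\ty E_8$, and let $v$ be an archimedean place at which $G$ has rank at least two. We write $[x,y]=xyx^{-1}y^{-1}$.

A star denotes the ultrapower along a fixed non-principal ultrafilter on $\mathbb N$. Put $k=K^*$ and $\oo=O^*$. An object is \emph{internal} if it is an ultraproduct, and \emph{standard} if it comes from a constant sequence. An ultraproduct of finite sets is \emph{hyperfinite}.

Places, completions, extension fields and algebraic groups over $k$ are understood to be internal, and so are compact open subgroups. Their dimensions are ordinary integers. We write $\A$ for the finite adeles of $k$, and $k_\Sigma$ for the product of the completions at a hyperfinite set $\Sigma$ of places. The archimedean places give $k_\infty$, and those other than $v$ give $k_\infty^v$. Topologies are generated by internal open sets.

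Weak and strong approximation, the Hasse principle, the Hasse--Minkowski theorem and Dirichlet's theorem on primes hold over $k$, coordinate by coordinate; see \cite[Chapters 6 and 7]{PR} for the group-theoretic statements. In contrast, the words \emph{generate} and \emph{perfect} keep their usual meaning and refer to finite products.

We write $x\approx y$ if $x$ and $y$ are infinitely close. We use \emph{overspill}: an internal property enjoyed by all standard neighbourhoods of a point is enjoyed by some infinitesimal neighbourhood.

Let $\Delta$ be a normal subgroup of finite index in $G(O)$, and let $N$ be the normal closure of $\Delta$ in $\Delta^*$. It is normalised by $G(\oo)=G(O)\Delta^*$. Our goal is the following.

\begin{theorem}\label{T:index}
The subgroup $N$ has finite index in $\Delta^*$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}, assuming Theorem \ref{T:index}]
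Give $\Delta$ the conjugation-invariant word norm of a finite generating set. The elements of $N$ are represented by bounded sequences. Let the sequences $(\gamma_{i,j})_j$, $1\le i\le m$, represent the cosets of $N$. If $\Delta$ were unbounded, there would be elements $\delta_j$ at distance more than $j$ from all $\gamma_{i,j}$, and $(\delta_j)$ would lie in no coset. So $\Delta$ is bounded.

By the Arithmeticity Theorem \cite{Mar}, for suitable $K$, $G$ and $\Delta$ the group $\operatorname{Ad}\Gamma$ contains a quotient of $\Delta$ with finite index. Boundedness clearly passes to overgroups of finite index. It passes to quotients and to extensions with finite kernel by \cite[Lemmas 2.9 and 2.10]{KLM}.
\end{proof}

\subsection*{Local generation}
In the rest of this section $H_1\le H$ are simply connected absolutely almost simple $k$-groups.

\begin{lemma}\label{L:local}
\textup{(a)} Let $W\le H(\A)$ be compact open. Each of the following sets generates an open subgroup of $H(\A)$: the commutators of elements of $W$; the $W$-conjugates of a non-central element of $H(k)$; the $W$-conjugates of $H_1(\A)\cap W$. For standard data this subgroup contains a standard open subgroup.

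\textup{(b)} Let $w$ be archimedean, and identify $H$ over $k_w$ with a standard group. If $s\in H(k_w)$ is standard and non-central, then the commutators $[s,g]$, $g\in H(k_w)$, generate $H(k_w)$. Consequently $H(k_w)$ is perfect and is normally generated by $H_1(k_w)$.
\end{lemma}

\begin{proof}
(a) We work over $K$ and bound the number of factors. By \cite[Lemma 4.1]{KLM}, a product of boundedly many elements of the given set and their inverses defines a dominant morphism $f\colon Y\to H$, where $Y$ is a product of copies of $H$ and $H_1$. The variables range over a set containing a compact open subgroup $\prod Y_p$. Every $f(Y_p)$ has non-empty interior. For almost all $p$, the Lang--Weil estimate and Hensel's lemma show that $f(Y_p)$ contains the preimage in $H(O_p)$ of a subset of $H(O/p)$ whose density is bounded below. For large $p$, a product of three such subsets is all of $H(O/p)$, by Gowers' trick \cite{NP}. Hence $\prod_p\big(f(Y_p)f(Y_p)^{-1}\big)^2$ is a neighbourhood of $1$.

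(b) These commutators generate a normal subgroup containing a standard non-central element, and simple Lie groups with finite centre are bounded \cite[Theorem 1.2]{KLM}. There are finitely many conjugacy classes of semisimple subgroups over $K_w$, so we may take $H_1$ to be standard over $k_w$ too.
\end{proof}

\subsection*{Thick subgroups and tame elements}
Assume now that $H_1$ and $H$ are isotropic at $v$. Then $H(k)$ is dense in $H(k_\infty^v)\times H(\A)$. A \emph{congruence subgroup} is a group $H(k)\cap W$ with $W\le H(\A)$ compact open.

\begin{definition}
A subgroup $U\le H(k)$, not necessarily internal, is \emph{thick} if it is normalised by a congruence subgroup and its closure contains $H(k_\infty^v)\times W$ for some compact open $W\le H(\A)$.
\end{definition}

\begin{lemma}\label{L:thick}
\textup{(a)} The intersection of two thick subgroups is thick.

\textup{(b)} Let $U$ be normalised by a congruence subgroup. If $U\cap H_1(k)$ is thick, or if $H$ is standard and $U$ contains a non-central element of $H(K)$, then $U$ is thick.
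\end{lemma}

\begin{proof}
(a) If a congruence subgroup $V$ normalises $U_1$ and $U_2$, then $[U_1\cap V,U_2\cap V]\subseteq U_1\cap U_2$. Take closures and apply Lemma \ref{L:local}.

(b) By strong approximation the closure of $U$ is normalised by some $H(k_\infty^v)\times W$. It contains $H(k_\infty^v)$ by Lemma \ref{L:local}(b), and then an open subgroup of $H(\A)$ by Lemma \ref{L:local}(a).
\end{proof}

In particular $N$ is thick. Let $\UU$ be a family of thick subgroups of $H(k)$ closed under conjugation and finite intersections. Call $g\in H(k)$ \emph{$\UU$-tame} if for every $U\in\UU$ there is a congruence subgroup $V$ with $[g,V]\subseteq U$. The identities
\[
[gg',\gamma]=g[g',\gamma]g^{-1}[g,\gamma],\qquad [g^{-1},\gamma]=g^{-1}[g,\gamma]^{-1}g
\]
show that these elements form a subgroup, which is clearly normal. When $\UU$ consists of all thick subgroups we just say \emph{tame}. Tame $k$-automorphisms $\theta$ are defined in the same way, using $\theta(\gamma)\gamma^{-1}$, and they also form a group.

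\begin{lemma}\label{L:comm}
Suppose that all elements of $H(k)$ are $\UU$-tame, and let $U\in\UU$.

\textup{(a)} Let $V$ be a congruence subgroup normalising $U$. If $g,g'\in V$ and $g'$ lies in the closure of $U$ in $H(\A)$, then $[g,g']\in U$.

\textup{(b)} Let $y,z\in H(\A)$. The double coset $U[y',z']U$ is the same for all $y',z'\in H(k)$ sufficiently close to $y,z$.
\end{lemma}

\begin{proof}
(a) Write $g'=u\gamma$, with $u\in U$ and $\gamma$ so close to $1$ that $[g,\gamma]\in U$. Then $[g,g']=[g,u]\,u[g,\gamma]u^{-1}\in U$.

(b) The group $U'=y'^{-1}Uy'$ does not depend on $y'$ near $y$. By (a) there is a congruence subgroup $V$ normalising $U'$ with $[V,V]\subseteq U'$. All $z'$ near $z$ lie in one coset $Vz_0$. As $z_0$ is $\UU$-tame, $[\gamma,z']\in U'$ for all these $z'$ and all $\gamma$ in a fixed congruence subgroup. Hence
\[
[y'\gamma,z']=y'[\gamma,z']y'^{-1}[y',z']\in U[y',z'].
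\]
Taking inverses deals with the second variable.
\end{proof}

\section{Spin groups and groups of type $\ty G_2$}\label{S:spin}

By a \emph{spin group} we shall mean a $k$-group $\Spin(q)$, where $q$ has dimension at least $6$ and Witt index at least $2$ at $v$. This section establishes the following result.

\begin{theorem}\label{T:spin}
\textup{(a)} If $H$ is a spin group, then every element of $H(k)$ is tame.

\textup{(b)} If $G$ has type $\ty G_2$, then some non-trivial element of $G(K)$ is tame.
\end{theorem}

Let $H$ be a spin group acting on $k^m$, or the group $G$ of type $\ty G_2$ acting on the octonions of trace zero, in which case $m=7$. Write $(\ ,\ )$ for the invariant bilinear form and $X$ for the quadric $(x,x)=1$. We use strong approximation for quadrics \cite[104:3]{OM}: if $q'$ is a non-degenerate form in at least four variables, isotropic at $v$, and $d\ne0$, then the rational points of $q'=d$ are dense in its adelic points away from $v$.

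\begin{lemma}\label{L:kneser}
If $v$ is real, assume that the form has signature $(r,s)$ there with $r\ge3$ and $s\ge2$. Let $a\in X(k)$ and let $U$ be thick. Then $Va\subseteq Ua$ for some congruence subgroup $V$.
\end{lemma}

\begin{proof}
After shrinking $U$, there is a group $W=H(k_\infty^v)\times\prod W_p$ such that $U$ is normal in $V=H(k)\cap W$ and dense in $W$. Write $x\sim y$ if $y\in Ux$.

\emph{Step 1.} For $n\in U$ close to $1$ in $H(k_\infty^v)$, the numbers $(a,na)$ lie in a fractional ideal and are bounded at the archimedean places other than $v$. Only a hyperfinite set of such numbers have absolute value at most $1$ at $v$. By density at one prime we can therefore choose $n\in U$ such that $t=(a,na)$ satisfies $|t|_v>1$.

The variety $P=\{(x,y)\in X^2:(x,y)=t\}$ is homogeneous under $H$. The stabiliser $H_0$ of $(a,na)$ is a form of $\Spin_{m-2}$, respectively of $\SL_2$, and it has strong approximation away from $v$. Also $H(k_v)$ is transitive on $P(k_v)$. Let $(x,y)\in P(k)\cap W(a,na)$. By the Hasse principle for $H_0$ we have $(x,y)=g(a,na)$ with $g\in H(k)$, and by strong approximation for $H_0$ we may take $g\in V$. Hence $y=gng^{-1}x\sim x$.

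The orbit $W(a,na)$ is open. By the theorems of Lang and Hensel, its $p$-component is $P(\oo_p)$ for $p$ outside a hyperfinite set $\Sigma$. Include in $\Sigma$ the archimedean places other than $v$, the primes over $2$, and the primes at which $\oo_p^m$ is not unimodular or not $W_p$-invariant.

\emph{Step 2.} At each place of $\Sigma$, move $a$ by a generic element of $W$ fixing $na$. This gives $a'\in X(k_\Sigma)$ such that $(a,a')$ and $(a,a',na)$ have invertible Gram matrices. Let $x,x'\in X(k)$ be close to $a,a'$ at $\Sigma$. Suppose that at each $p\notin\Sigma$ they are integral and $x\not\equiv\pm x'$ modulo $p$. We claim that $x\sim x'$.

Consider the points $c\in X$ with $(x,c)=(x',c)=t$. They form a quadric $q'=d\neq0$ in $\langle x,x'\rangle^\perp$, and $q'$ is isotropic at $v$ by the assumption on the signature. At $\Sigma$ the quadric has points close to $na$. For $p\notin\Sigma$, its reduction is an affine quadric whose quadratic part has rank at least $m-3\ge3$. So it has a smooth point, which lifts to $\oo_p$. Strong approximation gives a rational $c$ with $(x,c),(x',c)\in W(a,na)$. By Step 1, $x\sim c\sim x'$.

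\emph{Step 3.} Let $b\in Va$. Moving $b$ by $U$, we may assume that it is close to $a$ at $\Sigma$. It suffices to find one $x'$ for which Step 2 applies with both $x=a$ and $x=b$.

Choose an anisotropic vector $e$ orthogonal to $a$ and $b$. Choose $x_1\in X(k)$, integral outside $\Sigma$ and close to $a'$, such that $d=(x_1,e)$ satisfies $d\ne0$ and $d^2\neq(e,e)$. We look for $x'$ on the quadric $\{x\in X:(x,e)=d\}$. At almost every prime, all its integral points are distinct from $\pm a,\pm b$ modulo $p$, because $d$ is a unit and $e$ is integral. At any other $p\notin\Sigma$, rescale $e$ to be primitive. The reduction then has quadratic part of rank at least $4$, so it has more than four smooth points. Thus there is an integral point distinct from $\pm a,\pm b$ modulo $p$. Strong approximation now provides $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:spin}]
Let $\theta$ be an automorphism of $H$ that is trivial on the stabiliser of a vector $a$ as in Lemma \ref{L:kneser}. Apply the lemma to $U'=U\cap\theta^{-1}(U)$. Every $\gamma\in V$ is $u\gamma_0$ with $u\in U'$ and $\gamma_0a=a$. So $\theta(\gamma)\gamma^{-1}=\theta(u)u^{-1}\in U$, and $\theta$ is tame.

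(a) If $v$ is complex, rescaling the form shows that all reflections $\tau_a$ are tame, and these generate the orthogonal group. If $v$ is real, choose the sign of the form so that $r\ge3$. Then the reflections in vectors positive at $v$ are tame, and they generate a normal subgroup $R$ of the orthogonal group.

Suppose that $a,b$ are negative at $v$ and span a plane that is indefinite there. For any positive $e$ in this plane we have $\tau_a\tau_b=\tau_e\tau_{e'}$, and $e'$ is positive by comparison of spinor norms. Any two negative vectors are linked in this way through a third one, chosen close to a suitable isotropic vector at $v$. So all negative reflections agree modulo $R$. An element of $H(k)$ has trivial spinor norm, so it involves an even number of them and maps into $R$.

(b) By the Hasse--Minkowski theorem the octonion algebra over $K$ contains an element $a$ of trace zero with $a^2=-3$. The norm form on the elements of trace zero has signature $(3,4)$ if $v$ is real. Conjugation by the cube root of unity $(a-1)/2$ is an element of order three in $G(K)$, and it centralises the stabiliser of $a$.
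\end{proof}

\section{Unitary groups in three variables}\label{S:su3}

In this section $E/k$ is a quadratic extension with norm $\Nm$ and norm one group $E^1$. Let $h=\langle\ ,\ \rangle$ be a non-degenerate hermitian form on $E^3$, linear in the first variable, and put $M=\SU(h)$.

\begin{proposition}\label{P:su3}
A normal subgroup of $M(k)$ that is dense in $M(k_\infty)$ is equal to $M(k)$.
\end{proposition}

A \emph{reflection} multiplies an anisotropic line by some $\lambda\in E^1$ and fixes its orthogonal complement. Reflections generate $\Un(h)(k)$. We recall Wall's description of factorisations \cite{Wa}. For $\gamma\in\Un(h)$, the formula $f(x-\gamma x,y)=\langle x,y\rangle$ defines a non-degenerate sesquilinear form on $\Pi=\operatorname{im}(1-\gamma)$. Call a basis $(b_i)$ of $\Pi$ \emph{triangular} if $f(b_i,b_j)=0$ for $i<j$, and put $z_i=f(b_i,b_i)$. Then $h(b_i)=\Tr z_i$ and $f(b_j,b_i)=\langle b_j,b_i\rangle$ for $i<j$. Factorisations of $\gamma$ into $\dim\Pi$ reflections correspond to triangular bases of anisotropic vectors. The $i$th reflection has line $Eb_i$ and eigenvalue $-\bar z_i/z_i$. Such factorisations are thus parametrised by a Zariski open set of flags in $\Pi$.

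\begin{lemma}\label{L:wall}
Let $S$ be a finite set of places of $K$ containing the archimedean ones, and identify $\Un(h)$ over $k_S$ with a standard unitary group. Let $\Lambda_h=\{\gamma\in\Un(h)(k):\gamma\approx1\text{ at }S\}$. Then $\Lambda_h\cap M(k)=[\Lambda_h,\Lambda_h]$.
\end{lemma}

\begin{proof}
Fix a standard anisotropic line over $k_S$. Call a reflection \emph{small} if, at $S$, its line is infinitely close to this one and $\lambda\approx1$.

The small rational reflections generate $\Lambda_h$. Indeed, the product of three reflections is a dominant map onto $\Un(h)$. So, by overspill, any $\gamma\in\Lambda_h$ equals $\omega_1\omega_2^{-1}$ over $k_S$, where each $\omega_i$ is a product of three small reflections and $1-\omega_i$ is invertible. Approximate the factors of $\omega_2$ by rational reflections. Then $\omega_1=\gamma\omega_2$ is rational, and we approximate the flag of its factorisation by a rational flag.

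Let $C\le k^\times/\Nm E^\times$ be the group of classes that are local norms at $S$. After scaling $h$, the lines $Eb$ of small rational reflections have $h(b)\in C$. Every class occurs, by the Hasse--Minkowski theorem and weak approximation. Lines of the same class are $\Lambda_h$-conjugate, by Witt's theorem and weak approximation in the stabiliser. So the image of a small reflection in the abelianisation of $\Lambda_h$ is a function $t(x,\lambda)$ of its class $x$ and its eigenvalue, and it is a homomorphism in $\lambda$.

Take two small reflections with classes $x,x'$ and eigenvalues $\lambda,\lambda'\ne1$. Let their vectors $b,b'$ span a non-degenerate plane, and put $e_0=\langle b',b\rangle\ne0$. For their product, $(b,b')$ is a triangular basis with $z=h(b)/(1-\lambda)$ and $z'=h(b')/(1-\lambda')$. Any class in $C$ has representatives $\kappa\neq1$ arbitrarily close to $1$ at $S$. Put $\beta=(\kappa-1)z/e_0$. By the Hasse--Minkowski theorem and weak approximation we may move $b'$ slightly, keeping $h(b')$, so that $\langle b',b\rangle=e_0-\bar\beta z'$. Then $c=b+\beta b'$ satisfies
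\[
f(c,c)=z+\beta(e_0-\bar\beta z')+\beta\bar\beta z'=\kappa z .
\]
Complete $c$ to a triangular basis by $c'\in b'+Ec$. Comparing determinants gives $f(c',c')=z'/\kappa$. As $\kappa\to1$ the vectors $c,c'$ tend to $b,b'$, so the new reflections are small. Therefore
\[
t(\kappa x,\lambda)+t(x'/\kappa,\lambda')=t(x,\lambda)+t(x',\lambda').
\]
For $x=1$ and $x'=\kappa$ this says that the homomorphism $\lambda\mapsto t(\kappa,\lambda)-t(1,\lambda)$ is constant on the elements $\lambda\ne1$. Hence it is zero. So the image of $\gamma\in\Lambda_h$ in the abelianisation depends only on $\det\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:su3}]
Let $P$ be the subgroup and let $\Sigma$ be a hyperfinite set of places containing the archimedean ones. The closure of $P$ in $M(k_\Sigma)$ is normal. By Lemma \ref{L:local} it contains $M(k_\infty)$ and is open, so it contains all unipotent elements. At each prime $M$ is quasi-split, and its points are products of a bounded number of unipotents. Thus $P$ is dense in $M(k_\Sigma)$.

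Let $\ell=Eb$ be anisotropic, and scale $h$ so that $h(b)=1$. We claim that $P\ell=M(k)\ell$. Choose $n\in P$ such that $s=\langle nb,b\rangle$ has norm $x\notin\{0,\frac12,1\}$. If unit vectors $b_1,b_2$ satisfy $\Nm\langle b_1,b_2\rangle=x$, then $(Eb_1,Eb_2)$ is $M(k)$-conjugate to $(\ell,n\ell)$ by Witt's theorem. So these two lines lie in one $P$-orbit.

Given a unit vector $b'$, it therefore suffices to find a unit vector $c$ with $\langle c,b\rangle=s$ and $\langle c,b'\rangle=s\bar z/z$ for some $z\in E^\times$. Put $u=\langle b,b'\rangle$ and $\delta=\det h$, and suppose that $\Nm u\ne1$. Computing the Gram determinant of $b,b',c$ shows that $c$ exists if
\begin{equation}\label{E:quat}
(1-2x-\Nm u)\Nm z+x\Tr(uz^2)=\delta\Nm y
\end{equation}
has a non-zero solution $(z,y)\in E^2$. This is a quadratic equation in four variables over $k$.

Let $\Sigma$ consist of the archimedean places and the primes that divide $2$, ramify in $E$, or at which one of $x,1-2x,\delta$ is not a unit. At primes split in $E$ the equation is soluble. At an inert $p\notin\Sigma$ the left side takes a value of even valuation, which suffices: take $z=1$ if $u$ is not integral, and otherwise note that the left side is a non-zero form modulo $p$. At $\Sigma$, use $P$ to move $b'$ close to a generic rotation of $b$ about $nb$. For that rotation, $c=nb$ gives a solution with $z=1$ and $y$ invertible, and this is an open condition. The Hasse--Minkowski theorem now proves the claim.

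Let $\rho$ be a reflection with line $\ell$. The group $P\cap\rho^{-1}P\rho$ contains $[P,\rho^{-1}P\rho]$, so it is dense in $M(k_\infty)$ and the claim applies to it. Since $\rho$ centralises the stabiliser of $\ell$, we get $[\rho,M(k)]\subseteq P$. Thus $\Un(h)(k)$ normalises $P$ and acts trivially on $M(k)/P$. As $\Un(h)(k)=M(k)\rtimes E^1$, its commutator subgroup lies in $P$. By Lemma \ref{L:wall}, $P$ contains all elements of $M(k)$ infinitely close to $1$ in $M(k_\infty)$. Being dense, it is $M(k)$.
\end{proof}

\section{Rational points of exceptional groups}\label{S:rational}

\subsection*{Chambers and galleries}
Let $S_1$ be the finite set of primes of $K$ at which $G$ is not split. It is empty unless the type is $\ty E_7$. Choose a quadratic extension $E/K$ that is non-split at $S_1$, is split at $v$ if $G$ is, and is complex at all remaining real places. By the Hasse principle $E$ splits $G$. We write $E$ for $E^*$ as well.

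A \emph{chamber} is a Borel subgroup $B$ over $E$ opposite to its Galois conjugate $\bar B$. Chambers form an open subvariety $\X$ of the Weil restriction of the flag variety. It is homogeneous under $G$, the stabiliser of $B$ being the torus $T_B=B\cap\bar B$. Since the Dynkin diagram has no symmetry, conjugation acts on the characters of $T_B$ by $-1$. Hence the simple coroots identify $T_B$ with $(E^1)^r$, and the subgroups attached to closed root subsystems are defined over the field of definition of $B$.

For a set $J$ of vertices, let $L_J(B)$ be the corresponding derived Levi subgroup. It is simply connected. If $J$ has type $\ty A_m$, it is the special unitary group of a hermitian form on $E^{m+1}$. In particular $L_i(B)=\SL_1(D)$ for a quaternion algebra $D\supset E$. Two chambers are \emph{$J$-adjacent} if they lie in the same parabolic subgroup of type $J$. Such chambers have the same group $L_J$, and they form a homogeneous space under it.

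Number the vertices so that $1$ is a long end vertex. In types $\ty F_4$, $\ty E_7$, $\ty E_8$ let $1,2,3,4$ be a chain, starting on the longest arm in the last two cases. We fix $B_0\in\X(K)$ with the following properties.
\begin{enumerate}
\item $L_1(B_0)$ is isotropic at $v$.
\item In types $\ty E_7$ and $\ty E_8$, $\epsilon(\alpha_1)=\epsilon(\alpha_3)$ at each real place where $E$ is complex. Here $\epsilon$ is the character of the root lattice equal to $1$ on compact roots and $-1$ on non-compact ones.
\end{enumerate}
By weak approximation it suffices to find such a chamber at each place separately. For (2), take a root $\alpha$, non-compact if the place is $v$. Embed it as an end vertex of an extended $\ty D_4$ diagram, so that $\alpha+\delta_1+\delta_2+\delta_3+2\beta=0$. Then $\prod\epsilon(\delta_i)=\epsilon(\alpha)$, so $\epsilon(\delta_i)=\epsilon(\alpha)$ for some $i$. The Weyl group is transitive on chains of type $\ty A_3$, so $(\alpha,\beta,\delta_i)=(\alpha_1,\alpha_2,\alpha_3)$ for some chamber with the same torus.

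Put $\X^+=\X(k)\cap G(k_\infty)B_0$. All its elements satisfy (1) and (2). The main result of this section is the following.

\begin{theorem}\label{T:rational}
\textup{(a)} Let $Z$ be a normal subgroup of $G(k)$. In type $\ty G_2$, assume that $Z\cap G(K)\ne1$. In the other types, assume that $Z$ contains the commutator subgroup of $L_1(B)(k)$ for all $B\in\X^+$. Then $Z=G(k)$. In particular $G(k)$ is perfect.

\textup{(b)} Let $S$ be a finite set of places of $K$ containing the archimedean ones, and let $\Lambda=\{\gamma\in G(k):\gamma\approx1\text{ at }S\}$. In type $\ty E_7$ the group $\Lambda$ is perfect.
\end{theorem}

Fix $B\in\X(k)$ and a non-empty hyperfinite set $\Sigma$ of places. A \emph{factorisation} of $g\in G(k_\Sigma)$ is an expression $g=g_1\cdots g_\ell$ with $g_j\in L_{i_j}(B)(k_\Sigma)$. It is \emph{rational} if all the chambers $B_j=g_1\cdots g_jB$ belong to $\X(k)$. Note that $B_j$ is $i_j$-adjacent to its predecessor.

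\begin{lemma}\label{L:gallery}
There is $\ell_0\in\mathbb N$, depending only on $G$, with the following properties.

\textup{(a)} Every element of $G(k_\infty)$ has a factorisation of length at most $\ell_0$. For each neighbourhood $\mathcal O$ of $1$ in $G(k_\Sigma)$, all $g$ close enough to $1$ have such a factorisation with factors in $\mathcal O$.

\textup{(b)} If $gB\in\X(k)$, then any factorisation of $g$ becomes rational after an arbitrarily small change of its factors and the addition of at most $\ell_0$ factors arbitrarily close to $1$.
\end{lemma}

\begin{proof}
Let $i_1\cdots i_m$ be a reduced word for the longest element of the Weyl group. Any Borel subgroup opposite to $B$ is joined to $B$ by a unique gallery of this type. Galleries consisting of chambers form a non-empty open subset of the Weil restriction of the Bott--Samelson variety. It follows that the product map $L_{i_1}\times\dots\times L_{i_m}\times T_B\to G$ is dominant. Also $T_B$ is the product of its intersections with the $L_i$.

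So there is a non-empty open $\Omega\subset G(k_\Sigma)$ whose elements $\omega$ have factorisations $\omega_1\cdots\omega_{m+r}$ of this form with factors in $\mathcal O$, and have $\omega B$ opposite to $B$. If $\omega B\in\X(k)$, such a factorisation is rational by uniqueness of the gallery. The set $\Omega\Omega^{-1}$ gives the second part of (a). For (b), write
\[
g=g_1\cdots g_\ell\,\omega_{m+r}^{-1}\cdots\omega_1^{-1}\cdot\omega .
\]
Approximate all factors but the last by elements of the groups $L_i(B)(k)$. The last factor becomes an element $\omega'\in\Omega$ with $\omega'B\in\X(k)$, as required.

For the first part of (a) we may work over an archimedean $K_w$, where there are finitely many orbits of chambers. The groups $L_i$ generate the connected group $G(K_w)$, so products of bounded length cover any compact set. If $G(K_w)$ is not compact then neither is some $L_i$. The identity component of a maximal split torus is then a finite product of conjugates of a one-parameter subgroup of $L_i$, and the Cartan decomposition finishes the proof.
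\end{proof}

\subsection*{Generation by subgroups of rank two}
Let $S$ and $\Lambda$ be as in Theorem \ref{T:rational}(b), for any of our types. Put $\mu=\{g\in G(k_S):g\approx1\}$ and $\X_\mu=\X(k)\cap\mu B_0\subseteq\X^+$.

\begin{lemma}\label{L:phan}
The groups $\Lambda\cap L_J(B)(k)$, with $B\in\X_\mu$ and $|J|=2$, generate $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the group they generate. Consider the connecting map
\[
\xi\colon\X(k)\to H^1(k,T_{B_0})=(k^\times/\Nm E^\times)^r .
\]
Its fibres are the $G(k)$-orbits. It maps $\X_\mu$ into $C^r$, where $C$ is the group of classes that are local norms at $S$. Passing to a $J$-adjacent chamber changes only the coordinates in $J$. We need two observations.

First, if $B,B'\in\X_\mu$ are $J$-adjacent and $\xi(B)=\xi(B')$, then $B'=gB$ with $g\in L_J(B)(k)$. At $S$ the two chambers differ by an element of $\mu\cap L_J(B)(k_S)$. By weak approximation in $(E^1)^J$ we may take $g\in\Lambda$.

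Second, given $B\in\X_\mu$ and $c\in C$, there is an $i$-adjacent chamber in $\X_\mu$ for which the $i$th coordinate of $\xi$ is multiplied by $c$. Indeed, if $L_i(B)=\SL_1(D)$, then the possible multipliers are the reduced norms from $D$, and $c$ is one by the Hasse--Schilling theorem. As $c$ is a local norm at $S$, weak approximation in $L_i(B)$ moves the new chamber into $\X_\mu$.

These moves are thus well defined on $\Lambda'\backslash\X_\mu$. By the first observation they are multiplicative in $c$ and commute for different $i$. So they define an action of $C^r$ compatible with $\xi$.

Let $\gamma\in\Lambda$. By Lemma \ref{L:gallery} and overspill, $\gamma$ has a rational factorisation relative to $B_0$ with factors in $\mu$. So $\Lambda'\gamma B_0$ is obtained from $\Lambda'B_0$ by the action of an element of $C^r$. This element is $\xi(\gamma B_0)=1$. Therefore $\gamma\in\Lambda'(\Lambda\cap T_{B_0})=\Lambda'$.
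\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rational}]
(b) Every edge $J$ of the diagram of $\ty E_7$ extends to a subdiagram of type $\ty A_3$. So for $B\in\X_\mu$ the inclusion of $L_J(B)=\SU(h)$ in $G$ extends to $\Un(h)$, and over $k_S$ it is $\mu$-conjugate to a standard inclusion. By Lemma \ref{L:wall}, $\Lambda\cap L_J(B)(k)\subseteq[\Lambda,\Lambda]$. Any other $L_J$ with $|J|=2$ is a product of two groups $L_i$, each lying in the group of an edge. Apply Lemma \ref{L:phan}.

(a) We repeatedly apply Proposition \ref{P:su3} to $Z\cap M(k)$. Each time, density in $M(k_\infty)$ follows from weak approximation and Lemma \ref{L:local}(b).

\emph{Type $\ty G_2$.} The stabiliser $M_e$ of an anisotropic octonion $e$ of trace zero is a group $\SU(h)$ or $\SL_3$, and the proposition also holds for the latter. The Zariski dense group $Z\cap G(K)$ contains a non-central element of some standard $M_e$. So $M_e(k)\subseteq Z$. Given $\gamma\in G(k)$, choose an anisotropic $e'$ orthogonal to $e$ and $\gamma e$. As $M_e\cap M_{e'}$ is a form of $\SL_2$, we get $M_{e'}(k)\subseteq Z$. An element of $M_{e'}(k)$ takes $e$ to $\gamma e$, so $\gamma\in M_{e'}(k)M_e(k)\subseteq Z$.

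In the other types $Z$ is dense in $G(k_\infty)$. By Lemma \ref{L:phan}, with $S$ the set of archimedean places, it suffices to show that $L_J(B)(k)\subseteq Z$ for $B\in\X^+$ and $|J|=2$. The hypothesis gives $L_{12}(B)(k)\subseteq Z$. We can then pass from one subsystem of type $\ty A_2$ to any other that shares a root with it. This settles types $\ty E_7$ and $\ty E_8$. In type $\ty F_4$ it shows that $Z$ contains the $k$-points of the rank one groups of all long roots.

\emph{Type $\ty F_4$.} The group $L_{234}(B)$ is the unitary group of a hermitian space over a quaternion algebra $D$, with an orthogonal basis $a_1,a_2,a_3$. The groups of the lines $Da_i$ are long root groups, and $L_{23}(B)$ is the group of $Da_1+Da_2$. In particular $Z$ contains $\rho=\operatorname{diag}(-1,1,1)$.

Let $F\subset D$ be a quadratic subfield. Let $Y$ be an $F$-structure on $D^3$ on which the form takes values in $F$, with $Y\cap Da_1\ne0$. Then $\rho$ acts on $Y$ as a reflection and $[\rho,\SU(Y)(k)]\subseteq Z$. Hence $\SU(Y)(k)\subseteq Z$. This applies to $L_{34}(B)$, with $F=E$.

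Finally, let $\gamma\in L_{23}(B)(k)$. The normal subgroup $Z\cap L_{23}(B)(k)$ is dense at any prime that splits $D$. Multiplying $\gamma$ by one of its elements, we may assume that $\langle a_1,\gamma a_1\rangle$ generates a quadratic field $F$ and that $a_1,\gamma a_1,a_3$ is a basis of $D^3$. Let $Y$ be its $F$-span. Some element of $\SU(Y)(k)$ fixes $a_3$ and takes $a_1$ to $\gamma a_1$. It differs from $\gamma$ by an element of the group of $Da_2$, so $\gamma\in Z$.
\end{proof}

\section{Tameness in exceptional groups}\label{S:tame}

In type $\ty G_2$, let $\UU$ consist of all thick subgroups of $G(k)$. In the other types, let it consist of the thick subgroups $U$ such that $U\cap L_1(B)(k)$ is thick for all $B\in\X^+$. This family is closed under conjugation and finite intersections.

\begin{theorem}\label{T:tame}
The group $N$ belongs to $\UU$, and every element of $G(k)$ is $\UU$-tame.
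\end{theorem}

For $\ty G_2$ this follows from Theorems \ref{T:spin}(b) and \ref{T:rational}(a). We exclude that type for the rest of the section.

\begin{lemma}\label{L:envelope}
For $B\in\X^+$ there is a spin group $H$ with $L_{12}(B)\le H\le G$ and the following property. Let $\Sigma$ be a hyperfinite set of primes, and let $g\in G(k_\infty\times k_\Sigma)$ satisfy $gB\in\X(k)$. Then $L_{12}(gB)$ lies in a spin group that equals $g'Hg'^{-1}$ over $k_\Sigma$, where $g'$ is arbitrarily close to $g$ and $g^{-1}g'$ centralises $L_{12}(B)$.
\end{lemma}

\begin{proof}
In type $\ty F_4$ take $H=L_{123}(B)$ and $g'=g$. This is a form of $\Spin_7$ split at $v$.

In the other types, $L_{1234}(B)=\SU(h)$ on $E^5$ and $L_{12}(B)=\SU(Y)$ for a subspace $Y$ of dimension three. Consider the vectors $e\in Y^\perp$ with $h(e)\det Y=1$. This is a quadric in four variables over $k$. It has points at all primes, and at the real places by property (2), because $\epsilon(\alpha_1)\epsilon(\alpha_3)$ is the sign of the determinant of the space of $L_{123}(B)$. So it has a rational point $e$.

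Put $H=\SU(Y+Ee)$. The determinant of $Y+Ee$ is a norm, so $H=\Spin(q)$ for a six-dimensional quadratic form $q$ \cite[\S15.D]{KMRT}. At $v$ it is split or, by property (1), is $\SU(2,2)=\Spin(4,2)$. Thus $H$ is a spin group.

For $gB$, the corresponding quadric has a local point proportional to $ge$. Approximate it by a rational point. The special unitary group of the plane is transitive on the quadric, with open orbit maps, and it centralises $L_{12}$. This gives $g'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tame}]
Vertex $1$ is joined only to vertex $2$. Hence, if $B'$ is $i$-adjacent to $B$, then $L_1(B')\le L_{12}(B)$.

\emph{Step 1: $N\in\UU$.} The group $N\cap L_1(B_0)(k)$ is thick by Lemma \ref{L:thick}(b). Suppose that $B,B'\in\X^+$ are $i$-adjacent and that $N\cap L_1(B)(k)$ is thick. Let $H\ge L_{12}(B)$ be a spin group. Then $N\cap H(k)$ is thick. By Theorem \ref{T:spin} and Lemma \ref{L:comm}(a), it contains the commutator subgroup of a congruence subgroup of $H(k)$. So $N\cap L_1(B')(k)$ is thick by Lemma \ref{L:local}. By Lemma \ref{L:gallery}, every chamber of $\X^+$ is reached from $B_0$ in finitely many such steps.

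By Theorem \ref{T:rational}(a), it remains to show that $t=[y,z]$ is $\UU$-tame for $B\in\X^+$ and $y,z\in L_1(B)(k)$. It suffices to prove, for each $U\in\UU$, that
\begin{equation}\label{E:goal}
\gamma t\gamma^{-1}\in UtU\quad\text{for all $\gamma$ in some congruence subgroup.}
\end{equation}
Indeed, applying this to $U\cap t^{-1}Ut$ gives $[\gamma,t]\in U$.

\emph{Step 2: the choice of level.} For $B'\in\X^+$ and $a,b\in L_1(B')(\A)$, let $\mathcal D(a,b)$ be the double coset $U[a',b']U$, where $a',b'\in L_1(B')(k)$ are close enough to $a,b$. It is well defined and locally constant, by Lemma \ref{L:comm}(b) applied to a spin group containing $L_1(B')$. Moreover it can be computed using approximations from any such spin group.

Choose a hyperfinite set $\Sigma$ of primes and a compact open $W_0\le G(k_\Sigma)$ such that
\[
V=G(k)\cap\Big(W_0\times\prod_{p\notin\Sigma}G(\oo_p)\Big)
\]
normalises $U$ and $\mathcal D(y_\Sigma,z_\Sigma)=UtU$. Here we regard $G(k_\Sigma)$ as a subgroup of $G(\A)$.

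Let $H$ be given by Lemma \ref{L:envelope} for $B$, and write $L_1=L_1(B)$. By Lemma \ref{L:local}(a) there are open normal subgroups $W_1\ge W_2\ge\cdots$ of $W_0$ such that, for $m\ge1$:
\begin{itemize}
\item the closure of $U\cap L_1(k)$ in $L_1(\A)$ contains $L_1\cap W_1$;
\item the normal closure of $L_1\cap W_m$ in $H\cap W_0$ contains $H\cap W_{m+1}$;
\item the commutator subgroup of $L_1\cap W_m$ contains $L_1\cap W_{m+1}$.
\end{itemize}
Put $\ell=3\ell_0$. By Lemma \ref{L:gallery}, every $\gamma\in V$ close enough to $1$ at $\Sigma$ has a rational factorisation $g_1\cdots g_\ell$ in $G(k_\infty\times k_\Sigma)$, relative to $B$, whose factors have $\Sigma$-components in $W_{2\ell}$. We prove \eqref{E:goal} for these $\gamma$.

\emph{Step 3: the level along the gallery.} Let $B^j=g_1\cdots g_jB\in\X^+$, and let $p_j\in W_0$ be the $\Sigma$-component of $g_1\cdots g_j$. Let $H_j\ge L_{12}(B^j)$ be the spin group from Lemma \ref{L:envelope}. Over $k_\Sigma$ the pair $(H_j,L_1(B^j))$ is $W_0$-conjugate to $(H,L_1)$. So the last two properties of the groups $W_m$ hold for it too. We claim that, for $0\le j<\ell$,
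\[
L_1(B^j)\cap W_{2j+1}\subseteq\overline{U\cap L_1(B^j)(k)},\qquad H_j\cap W_{2j+2}\subseteq\overline{U\cap H_j(k)},
\]
with closures taken in $G(\A)$.

The first inclusion holds for $j=0$. It implies the second, since the closure of $U\cap H_j(k)$ is normalised by $H_j\cap W_0$, by strong approximation. Assume the second inclusion. Points of $L_1(B^{j+1})(k)$ close to $L_1(B^{j+1})\cap W_{2j+2}$ lie in $V$ and in the open group $\overline{U\cap H_j(k)}$. Their commutators lie in $U$, by Lemma \ref{L:comm}(a) for $H_j$. This gives the first inclusion for $j+1$.

\emph{Step 4: transport.} Put $\mathcal D_j=\mathcal D(p_jy_\Sigma p_j^{-1},p_jz_\Sigma p_j^{-1})$. If $i_{j+1}\notin\{1,2\}$, then $g_{j+1}$ centralises $L_1$ and $\mathcal D_{j+1}=\mathcal D_j$. Otherwise $p_{j+1}p_j^{-1}\in H_j\cap W_{2\ell}$, and by Step 3 this is a limit of elements $u\in U\cap H_j(k)$. Compute both double cosets in $H_j$. Conjugating good approximations for $\mathcal D_j$ by such a $u$ gives good approximations for $\mathcal D_{j+1}$. So again $\mathcal D_{j+1}=\mathcal D_j$. As $p_\ell=\gamma_\Sigma$ and $\gamma$ normalises $U$, we obtain
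\[
UtU=\mathcal D_0=\mathcal D_\ell=\gamma\mathcal D_0\gamma^{-1},
\]
which is \eqref{E:goal}.
\end{proof}

\section{Finiteness of the central kernel}\label{S:symbols}

In this section we prove Theorem \ref{T:index}. By Lemma \ref{L:local} there is a standard compact open $W=\prod W_p\le G(\A)$ such that $V=G(k)\cap W$ lies in $G(\oo)$ and $N\cap V$ is dense in $W$. The index of $V$ in $G(\oo)$ is finite, so we must show that
\[
Q=V/(N\cap V)
\]
is finite. By Theorem \ref{T:tame} and Lemma \ref{L:comm}(a), $Q$ is abelian. We write it additively, and denote the quotient map by $\chi$. By density, $\chi$ maps every congruence subgroup of $V$ onto $Q$.

Fix a finite set $S_0$ of places of $K$ containing $S_1$, the archimedean places and the primes over $6$. We take it so large that outside $S_0$ each $W_p$ is the group of integral points of the Chevalley group.

\subsection*{A central extension}
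For $x\in G(\A)$, consider the germs at $x$ of $Q$-valued functions $f$ on $G(k)$ such that $f(g\gamma)=f(g)+\chi(\gamma)$ whenever $g$ and $g\gamma$ are near $x$. They form a $Q$-torsor. Multiply germs at $x$ and $x'$ by the rule $(ff')(gg')=f(g)+f'(g')$.

This is well defined provided that $\chi(g'^{-1}\gamma g')=\chi(\gamma)$ for all $g'$ near $x'$ and $\gamma$ near $1$. That holds for one $g'$ by Theorem \ref{T:tame}, and then on the coset $g'V$ because $Q$ is abelian. We obtain a central extension
\[
0\to Q\to\widetilde G\to G(\A)\to1 .
\]
It splits over $G(k)$, by sending $g$ to the germ vanishing at $g$. It splits over $W$, by taking the germs of $\chi$. On $V$ these two splittings differ by $\chi$.

For commuting $x,y\in G(\A)$, let $x\star y\in Q$ be the commutator of their lifts. It is bimultiplicative, and it vanishes on $G(k)$ and on $W$. It is locally constant on any commutative subgroup, because conjugation by a given element preserves the splitting over $W$ near $1$.

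Let $\Sigma$ be a hyperfinite set of primes outside $S_1$. Then $G(k_\Sigma)$ is a Chevalley group. It is perfect, so its lifts commute with those of the complementary factor of $G(\A)$. Fix long roots $\alpha,\beta$ at an angle of $120^\circ$, and put
\[
c(a,b)=\alpha^\vee(a)\star\beta^\vee(b),\qquad a,b\in k_\Sigma^\times .
\]
We write $c_\Sigma$ or $c_p$ to indicate the primes used. The symbol is additive over finite partitions of $\Sigma$. Outside $S_0$ it vanishes on pairs of units. Let $Q_1\le Q$ be generated by all the symbols.

\begin{lemma}\label{L:H2}
\textup{(a)} A class in $H_2(G(k_\Sigma),\mathbb Z)$ vanishes if it vanishes over every residue field of the ring $k_\Sigma$.

\textup{(b)} The image of $H_2(G(k_\Sigma),\mathbb Z)$ in $Q$ lies in $Q_1$.

\textup{(c)} We have $c(a,b)=-c(b,a)$, and $c(a,1-a)=0$ when $1-a$ is invertible.

\textup{(d)} Let $\Sigma$ avoid $S_0$, let $x$ be integral, and let $a\in k_\Sigma^\times$ have positive valuation at each prime of $\Sigma$. Then $c(1-ax,a)=0$.
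\end{lemma}

\begin{proof}
Over a field $F$ of characteristic zero, the Chevalley groups of our types have $H_2(G(F),\mathbb Z)=K_2(F)$. For long roots $\alpha,\beta$, the class of the commuting pair $\alpha^\vee(a),\beta^\vee(b)$ is $\langle\alpha,\beta^\vee\rangle\{a,b\}$, up to a fixed sign \cite{Mat,St}.

The ring $R=k_\Sigma$ is von Neumann regular. Its spectrum is compact and totally disconnected, and each residue field is a filtered colimit of direct factors of $R$. The functor $H_2(G(-),\mathbb Z)$ commutes with these colimits. It also commutes with finite products of direct factors, because their groups of points are perfect. So a class that is zero, or is a sum of symbols, over a residue field is so over a direct factor. Compactness gives (a) and (b), and (a) gives (c).

For (d), choose a unit $y$ that is not congruent to $x$ at any prime of $\Sigma$. Then $y'=(x-y)/(1-ay)$ is a unit and $1-ax=(1-ay)(1-ay')$. By (c), $c(1-ay,a)=-c(1-ay,y)=0$, and likewise for $y'$.
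\end{proof}

\subsection*{Reciprocity from quaternions}
Call $a\in k$ \emph{admissible} if $a\approx1$ at all places of $S_0$ other than $v$. For $a,b\in k^\times$, put $\delta(a,b)=c_\Sigma(a,b)$, where $\Sigma$ consists of the primes outside $S_0$ at which $a$ or $b$ is not a unit. This pairing is bimultiplicative.

\begin{lemma}\label{L:recip}
If $a$ and $b$ are admissible, then $4\delta(a,b)=0$.
\end{lemma}

\begin{proof}
Write $L_1(B_0)=\SL_1(D)$. The algebra $D$ is split at $v$, and we may assume that $S_0$ was chosen to contain the places where it ramifies. For $z\in D$ put $t=z/\bar z$ and $t'=(1-z)/(1-\bar z)$. Choose $z_0\in D$ over $K$ with distinct eigenvalues, so close to $2$ at the primes of $S_0$ that the corresponding $t,t'$ lie in $W_p$ there. Let $a_0,b_0$ be the reduced norms of $z_0$ and $1-z_0$.

Suppose that $(a,b)\approx(a_0,b_0)$ at $S_0\setminus\{v\}$. By the Hasse--Minkowski theorem and weak approximation, there is $z\in D\otimes k$ with $z\approx z_0$ at these places such that $z$ and $1-z$ have reduced norms $a$ and $b$. The elements $t,t'$ of $G(k)$ commute, so $t\star t'=0$. Their components lie in $W$ away from a hyperfinite set $\Sigma$ disjoint from $S_0$, which we take to contain all primes contributing to $\delta(a,b)$. Hence $t_\Sigma\star t'_\Sigma=0$.

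Let $F$ be a residue field of $k_\Sigma$, and let $F'$ be generated over $F$ by the eigenvalues $z_1,z_2$ of $z$. Over $F'$, the elements $t,t'$ are the values of one long coroot at $z_1/z_2$ and $(1-z_1)/(1-z_2)$. By the Steinberg relation, the class of this pair is, up to the fixed sign,
\[
2\Big\{\frac{z_1}{z_2},\frac{1-z_1}{1-z_2}\Big\}=-2\{z_1,1-z_2\}-2\{z_2,1-z_1\}=-2\{a,b\}.
\]
The kernel of $K_2(F)\to K_2(F')$ is killed by $2$, by the transfer. So Lemma \ref{L:H2}(a) gives $4\delta(a,b)=\pm2\,t_\Sigma\star t'_\Sigma=0$.

For admissible $a,b$, apply this to each term of
\[
\delta(a,b)=\delta(aa_0,bb_0)-\delta(aa_0,b_0)-\delta(a_0,bb_0)+\delta(a_0,b_0).\qedhere
\]
\end{proof}

The next lemma does not follow from Lemma \ref{L:H2}(d), because the valuation of $x$ may be infinitely larger than that of $1-u$.

\begin{lemma}\label{L:wild}
If $p\notin S_0$, $u\in1+p\oo_p$ and $x\in k_p^\times$, then $4c_p(u,x)=0$.
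\end{lemma}

\begin{proof}
For coprime admissible $a,b\in\oo$, put $(b|a)=4c_\Sigma(b,a)$, where $\Sigma$ is the set of primes dividing $a$. This is additive in $b$. It depends only on $b$ modulo $a$, by Lemma \ref{L:H2}(d). Lemma \ref{L:recip} gives $(b|a)=(a|b)$.

We may assume that the valuation $n\in\mathbb Z^*$ of $x$ is positive and congruent to $1$ modulo $6$, since such $x$ generate $k_p^\times$. By strong approximation for the additive group, choose $a\in\oo$ with valuation $1$ at $p$, very close to $1$ at $S_0\setminus\{v\}$. Then choose $d\in\oo$, very close to $0$ at $S_0\setminus\{v\}$, such that $b=1-ad$ is very close to $u$ at $p$ and to $1$ at the other primes dividing $a$. Then $(b|a^n)=4c_p(u,x)$. By the Cayley--Hamilton theorem,
\[
\begin{pmatrix}a&1\\-b&d\end{pmatrix}^n=\begin{pmatrix}e&g\\-gb&e'\end{pmatrix},\qquad e\equiv e'\!\!\pmod g,\qquad e\equiv a^n\!\!\pmod b,\qquad ee'+g^2b=1 .
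\]
At $S_0\setminus\{v\}$ the matrix on the left is a power of a matrix close to $\left(\begin{smallmatrix}1&1\\-1&0\end{smallmatrix}\right)$, which has order $6$. Since $a$ and $d$ are chosen after $n$, we can make $a^n$, $b$, $e$ and $g$ admissible. Now $g^2b\equiv1\pmod e$ and $e^2\equiv1\pmod g$, so
\[
(b|a^n)=(a^n|b)=(e|b)=(b|e)=-2(g|e)=-2(e|g)=-(e^2|g)=0 .\qedhere
\]
\end{proof}

\subsection*{Reciprocity from tori}
Let $\Sigma$ be a hyperfinite set of primes outside $S_1$. Choose a totally imaginary quadratic extension $F/k$ that is split at $\Sigma$ and non-split at the remaining primes of $S_0$. It splits $G$, so a chamber for $F/k$ gives a torus with coroots $\alpha^\vee,\beta^\vee\colon F^1\to G(k)$. At each split prime $p$, choose a prime of $F$ above it and so regard $F^1$ as a subgroup of $k_p^\times$.

Call $t\in F^1$ \emph{good} if $\alpha^\vee(t),\beta^\vee(t)\in W_p$ at all non-split primes $p$. Good elements form an internal subgroup, defined by congruences at a hyperfinite set of non-split primes. If $t,t'$ are good, then
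\begin{equation}\label{E:torus}
c_\Xi(t,t')=0
\end{equation}
for any hyperfinite set $\Xi\supseteq\Sigma$ of split primes outside which $t$ and $t'$ are units. Indeed, we may enlarge $\Xi$ until all other components of $\alpha^\vee(t)$ and $\beta^\vee(t')$ lie in $W$. Over $k_\Xi$ our torus is conjugate to the standard split torus, so $c_\Xi(t,t')=\alpha^\vee(t)\star\beta^\vee(t')=0$.

Write $t=z/\bar z$ and apply Dirichlet's theorem to $z\in F$. This shows that a good $t$ can approximate prescribed values at any hyperfinite set of split primes, while being a unit elsewhere except at one further split prime, where its valuation is $\pm1$. We call this its \emph{extra prime}. It can be chosen outside any given hyperfinite set, and we always choose it outside $S_0$ and distinct from all primes used before.

The use of Dirichlet's theorem in the next proof goes back to \cite{BMS,CK}.

\begin{proposition}\label{P:finite}
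The group $Q_1$ is finite.
\end{proposition}

\begin{proof}
Let $d=[K:\mathbb Q]$, and let $\nu\in\mathbb N$ be the largest integer such that $(\mathbb Z/\nu)^\times$ has exponent dividing $2d$. Write $\pi$ for a uniformiser at the prime under consideration.

\emph{Claim.} If $p\notin S_0$ and $u\in\oo_p^\times$, then $4\nu\,c_p(u,\pi)=0$.

Take $\Sigma=\{p\}$. Choose a good $t$ with valuation $1$ at $p$ and extra prime $p'$. Choose good elements $t_i=z_i/\bar z_i$, $i=1,2$, congruent to $u$ modulo $p$ and to $1$ modulo $p'$, where $z_i$ generates a prime of $F$ above the extra prime $q_i$. Let $n_i$ be the absolute norm of $z_i$, which is the cardinality of $\oo/q_i$.

We can arrange that $\gcd(n_1-1,n_2-1)$ divides $\nu$. Indeed, for each rational prime $l$ dividing $n_1-1$, we may multiply the unit prescribed for $z_2$ above $l$ by any $x\in\mathbb Z_l^\times$. This does not affect the conditions on $t_2$, and it multiplies the prescribed value of $n_2$ by $x^{2d}$. By the definition of $\nu$, some $x$ makes the $l$-adic valuation of $n_2-1$ at most that of $\nu$.

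Let $m\in(n_i-1)\mathbb Z^*$. Then \eqref{E:torus} reads
\[
c_p(t_i,t^m)+c_{p'}(t_i,t^m)+c_{q_i}(t_i,t^m)=0 .
\]
Here $t_i\equiv1$ modulo $p'$ and $t^m\equiv1$ modulo $q_i$. So Lemma \ref{L:wild} gives $4c_p(u,\pi^m)=0$. As $\nu$ is a sum of two such numbers $m$, the claim follows.

Now consider finitely many symbols $c_{\Sigma_i}(a_i,b_i)$, and suppose first that the sets $\Sigma_i$ are disjoint. Let $\Sigma$ be their union. Choose a good $t_i$ close to $a_i$ at $\Sigma_i$ and to $1$ at the rest of $\Sigma$, with extra prime $p_i$. Then choose a good $t'$ close to $b_i$ at each $\Sigma_i$ and to $1$ at each $p_i$, with extra prime $q\nmid2\nu$. By \eqref{E:torus},
\[
c_{\Sigma_i}(a_i,b_i)=-c_q(t_i,t')\in c_q(\oo_q^\times,\pi).
\]
In particular any single symbol can be moved to a new prime, so the assumption of disjointness is harmless. Thus each finitely generated subgroup of $Q_1$ lies in some $c_q(\oo_q^\times,\pi)$ with $q\nmid 2\nu$. By the claim this is a quotient of $\oo_q^\times/(\oo_q^\times)^{4\nu}$, which has order at most $4\nu$. Hence $|Q_1|\le4\nu$.
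\end{proof}

\begin{proof}[Proof of Theorem \ref{T:index}]
By Proposition \ref{P:finite} it suffices to show that $Q=Q_1$. Consider the extension $\widetilde G/Q_1$. By Lemma \ref{L:H2}(b) it splits over each perfect group $G(k_\Sigma)$ with $\Sigma\cap S_1=\emptyset$. It also splits over $\prod_{p\notin\Sigma\cup S_0}W_p$. The latter group is perfect too, since a Chevalley group over a local ring is a bounded product of root subgroups, and root elements are commutators when $6$ is invertible.

Splittings over perfect groups are unique, and lifts of a perfect group commute with lifts of its centraliser. So these splittings, together with the given one over $W_{S_1}=\prod_{p\in S_1}W_p$, combine to a splitting over the open subgroup
\[
W'=\{x\in G(\A):x_p\in W_p\text{ for }p\in S_1\}.
\]
It agrees with the original splitting on $[W,W]$, which is open by Lemma \ref{L:local}. Comparing it with the splitting over $G(k)$ gives a homomorphism
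\[
\varphi\colon G(k)\cap W'\to Q/Q_1
\]
that agrees with $\chi$ modulo $Q_1$ on a congruence subgroup.

If $S_1$ is empty, then $\varphi=0$ because $G(k)$ is perfect. Otherwise the type is $\ty E_7$. Apply Theorem \ref{T:rational}(b), with $S$ consisting of $S_1$ and the archimedean places, to see that $\varphi$ kills $\Lambda$. By weak approximation $\varphi$ then extends to a homomorphism on $G(k_\infty)\times W_{S_1}$ with open kernel. This homomorphism is trivial on the perfect group $G(k_\infty)$.

In both cases $\varphi$ vanishes on a congruence subgroup. Since $\chi$ maps every congruence subgroup of $V$ onto $Q$, we conclude that $Q=Q_1$.
\end{proof}

\end{document}
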